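\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Sig}{\Sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\re}{\operatorname{Re}}
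\newcommand{\im}{\operatorname{Im}}
\newcommand{\Span}{\operatorname{span}}
\newcommand{\Area}{\operatorname{Area}}

\title[Non-holomorphic stable minimal surfaces in flat tori]{Non-holomorphic stable minimal surfaces\\ in flat tori of dimension at least five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Micallef proved that a closed oriented stable minimal surface in a flat torus is holomorphic if the torus has dimension at most four or the surface has genus at most three. We show that these are the only such cases: every flat torus of dimension $n\ge5$ contains infinitely many immersed non-holomorphic stable minimal surfaces of each genus $g\ge4$. To our knowledge, no example was known in dimension five or six. We also give an explicit embedded example of genus four in a five-dimensional torus, namely the graph of a holomorphic map over Schoen's I-WP surface. The proof compares area with energy and sorts the Teichm\"uller directions by their type under a conformal automorphism, which need not come from a symmetry of the torus.
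\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A \emph{flat torus} is a quotient $\T=\R^n/\Lambda$ of Euclidean space by a lattice. A minimal immersion $X:\Sig\to\T$ of a surface is \emph{stable} if the second variation of area,
\[
  S(f,f)=\int_\Sig\bigl(|(df)^\perp|^2-|(df)^\top|^2\bigr)\,dA,
\]
is non-negative for every normal field $f$. Its \emph{nullity} is the dimension of $\ker S$, and it is \emph{full} if its tangent planes span $\R^n$. The surfaces we consider in tori are always closed, connected, and oriented.

The basic examples come from complex geometry. We call $X$ \emph{holomorphic} if the span of its tangent planes carries an orthogonal complex structure for which $dX$ is complex linear. Such an immersion is stable by Wirtinger's inequality, and one would like to know when the converse is true. M.~Micallef proved the converse for $n\le4$, and for hyperelliptic surfaces in every dimension \cite{Mic84,Mic86}. He also obtained results for complete surfaces in $\R^n$, which have recently been extended under additional hypotheses, such as the stability of all finite covers \cite{FS23,CKM25,ST26,LW26}.

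The converse fails in high dimensions. C.~Arezzo and Micallef showed that the Abel--Jacobi embedding of a non-hyperelliptic curve of genus $g\ge4$ deforms to non-holomorphic stable minimal surfaces in tori of dimension $2g\ge8$ \cite{AM00}. See \cite{Eji02} for further work on tori and \cite{AMP02} for complete examples in Euclidean space. To our knowledge, it has remained open whether Micallef's theorem extends to tori of dimension five or six.

We show that it does not, and we decide the question for every flat torus and every genus.

\begin{theorem}\label{thm:main}
Let $n\ge5$ and $g\ge4$, and let $\T$ be any flat torus of dimension $n$. Then there is a sequence of stable minimal immersions of surfaces of genus $g$ into $\T$, with areas tending to infinity, none of which is holomorphic. They have no branch points and do not factor through non-trivial coverings of surfaces. They are full if $n\le2g$, and surjective on fundamental groups if $n<2g$.
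\end{theorem}

\begin{remark}
Neither bound can be lowered. The case $n\le4$ and the hyperelliptic case are Micallef's theorems, and minimal surfaces of genus one in $\T$ are totally geodesic. A non-hyperelliptic minimal surface of genus three is holomorphic by Lemma~\ref{lem:holo}, since its canonical curve lies on no conic. Thus, for a given flat torus of dimension $n$, \emph{all stable minimal immersions of genus $g$ are holomorphic if and only if $n\le4$ or $g\le3$.}
\end{remark}

In the extremal case $n=5$, $g=4$, there is an explicit embedded example. A.~Schoen's I-WP surface is an embedded minimal surface of genus four in the torus $\T^3$ of the body-centered cubic lattice \cite{Sch70,Kar89}. Let $C$ be the hexagonal flat two-torus, and let $C_\lambda$ be $C$ with its lengths multiplied by $\lambda$.

\begin{theorem}\label{thm:iwp}
There is a holomorphic map $\phi$ from the I-WP surface onto $C$ such that, for all large $\lambda$, the graph of $\phi$ is a full, embedded, non-holomorphic, stable minimal surface in $\T^3\times C_\lambda$, of nullity five. Every flat torus sufficiently close to $\T^3\times C_\lambda$ also contains an embedded non-holomorphic stable minimal surface of genus four.
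\end{theorem}

We do not claim that the immersions of Theorem~\ref{thm:main} are embeddings.

\begin{remark}
Our method comes from H.~Tran's computation of the Morse index of prismatic free boundary minimal surfaces \cite{Tra26}; see also Karpukhin and Schulz \cite{KS26}. Tran applies the comparison of area and energy due to Ejiri and Micallef \cite{EM08} to one symmetry type at a time, and counts the Teichm\"uller directions of each type. In a flat torus the energy is convex in the map, so any instability comes from these directions. We sort them by type under an automorphism which multiplies the Weierstrass data by cube roots of unity. Such an automorphism need not be induced by an isometry of the torus.
\end{remark}

The proof of Theorem~\ref{thm:main} has four steps.
\begin{itemize}[leftmargin=*,itemsep=2pt]
\item \emph{Step 1: a criterion by symmetry type} (Proposition~\ref{prop:criterion}). To a minimal surface in $\R^3$ we adjoin a large holomorphic coordinate. This makes the Hessian of the energy positive in every Teichm\"uller direction except possibly those in which the new coordinate stays holomorphic. On the latter, the indefinite part of the Hessian couples only certain pairs of types.
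\item \emph{Step 2: genus four} (Proposition~\ref{prop:four}). On a cyclic triple cover of the sphere, the remaining directions all have one type, and this type is not coupled to itself.
\item \emph{Step 3: higher genus} (Proposition~\ref{prop:handles}). We attach small handles and minimize the energy over their positions, shapes, and neck parameters.
\item \emph{Step 4: the lattice} (\S\ref{ssec:lattice}). The periods for which the construction works contain an open cone, so they can be taken in any given lattice. A similar scaling argument was used by Meeks \cite{Mee90} in dimension three.
\end{itemize}

\subsection*{Organization}
Section~\ref{sec:prelim} recalls the relation between area, energy, and period matrices. Section~\ref{sec:types} contains Steps~1 and~2 and the proof of Theorem~\ref{thm:iwp}. Section~\ref{sec:genus} contains Steps~3 and~4 and ends with the proof of Theorem~\ref{thm:main}.

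\section{Preliminaries}\label{sec:prelim}

The material in this section is essentially known. We prove it in the form needed later.

\subsection{Conventions}
We write $\langle\cdot,\cdot\rangle$ for the complex bilinear extension of the Euclidean inner product, and $|v|^2=\langle v,\bar v\rangle$. A vector $v$ is \emph{null} if $\langle v,v\rangle=0$.

For $g\ge2$, let $\cT_g$ be the space of Riemann surfaces of genus $g$ with a symplectic homology basis $A_1,\dots,A_g,B_1,\dots,B_g$. It is a complex manifold of dimension $3g-3$, covered by Teichm\"uller space. A \emph{period vector} is an element $\rho=(a,b)$ of $(\R^n)^g\times(\R^n)^g$. On each $\Sig\in\cT_g$ there is a unique $\C^n$-valued holomorphic one-form $\omega=\omega_{\rho,\Sig}$ such that $\re\omega$ has periods $a_l$ on $A_l$ and $b_l$ on $B_l$. We put
\[
  E_\rho(\Sig)=\frac12\int_\Sig|\re\omega|^2\,dA .
\]
Both $\omega$ and $E_\rho(\Sig)$ depend smoothly on $(\rho,\Sig)$. If $\rho\in\Lambda^{2g}$, then $X=\re\int\omega$ is a harmonic map from $\Sig$ to $\R^n/\Lambda$ of energy $E_\rho(\Sig)$. It is a conformal minimal immersion exactly when $\langle\omega,\omega\rangle=0$ and $\omega$ has no zeros.

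We call $\omega$ \emph{isotropic} if $\langle\omega(p),\omega(q)\rangle=0$ for all $p,q\in\Sig$. The following test is taken from \cite{AM00}.

\begin{lemma}\label{lem:holo}
A conformal minimal immersion $X=\re\int\omega$ is holomorphic if and only if $\omega$ is isotropic.
\end{lemma}

\begin{proof}
If $X$ is holomorphic for $J$, then $\omega$ takes values in the $\ii$-eigenspace of $J$, on which $\langle\cdot,\cdot\rangle$ vanishes. Conversely, if $\langle\cdot,\cdot\rangle$ vanishes on the span $I$ of the values of $\omega$, then $I$ and $\bar I$ are Hermitian orthogonal. We let $J$ act by $\ii$ on $I$ and by $-\ii$ on $\bar I$.
\end{proof}

\subsection{Teichm\"uller directions}
Fix $\Sig\in\cT_g$, and let $\cQ$ be its space of holomorphic quadratic differentials. Let $\cB$ be the space of harmonic Beltrami differentials, that is, of quotients of $\bar q$, $q\in\cQ$, by the hyperbolic metric. The pairing $(\mu,q)=\int\mu q\,d^2z$ identifies $\cB$ with the dual of $\cQ$; here $d^2z$ is Lebesgue measure in a conformal coordinate. For small $\mu$, let $\Sig_\mu$ be the surface with conformal structure $|dz+\mu\,d\bar z|^2$. Then $\mu\mapsto\Sig_\mu$ is a chart of $\cT_g$ near $\Sig$ \cite{IT92}.

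For a scalar holomorphic one-form $\theta$ and $\mu\in\cB$, the $(0,1)$-form $\mu\theta$ has an orthogonal decomposition
\[
  \mu\theta=\bar\partial W_\mu+\psi_\mu,
\]
where $W_\mu$ is a function and $\psi_\mu$ is antiholomorphic. Let $D(U,V)=\int U_{\bar z}V_z\,d^2z$. This bilinear form is symmetric, and it is real and non-negative on real functions. With norms taken with respect to $d^2z$, we define
\[
  \cL_\theta(\mu)=\|\psi_\mu\|^2,\qquad \cD_\theta(\mu,\mu')=D(W_\mu,W_{\mu'}),\qquad
  \cH_\theta(\mu)=\cL_\theta(\mu)-\re\cD_\theta(\mu,\mu).
\]
Two consequences of the definitions will be used:
\begin{gather}
  \cL_\theta(\mu)=0\iff(\mu,\theta\theta')=0\ \text{ for all holomorphic one-forms }\theta',\label{eq:kerL}\\
  \cH_{\lambda\theta}+\cH_{-\ii\lambda\theta}=2\lambda^2\cL_\theta\qquad(\lambda\in\R).\label{eq:pair}
\end{gather}

\begin{lemma}\label{lem:second}
Let $\omega_{\rho,\Sig}=(\omega_1,\dots,\omega_n)$ and $\mu\in\cB$. Then, for real $t\to0$,
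\[
  E_\rho(\Sig_{t\mu})=E_\rho(\Sig)-t\re\bigl(\mu,\langle\omega,\omega\rangle\bigr)+t^2\sum_{k=1}^n\cH_{\omega_k}(\mu)+O(t^3).
\]
In particular, $\Sig$ is a critical point of $E_\rho$ if and only if $\langle\omega,\omega\rangle=0$.
\end{lemma}

\begin{proof}
It is enough to treat one component $\omega=h\,dz$. Harmonic forms minimize the energy in their cohomology class. So $E_\rho(\Sig_{t\mu})$ is the least energy on $\Sig_{t\mu}$ of a form $\re\omega+t\,dV$ with $V$ real. This energy is
\[
  \frac12\int\frac{|\bar h+2tV_{\bar z}-t\mu(h+2tV_z)|^2}{1-t^2|\mu|^2}\,d^2z .
\]
The $L^2$ inner products of $\Sig$ and $\Sig_{t\mu}$ differ by $O(t)$, and $\re\omega$ is orthogonal to exact forms on $\Sig$. Hence, $\|dV\|$ stays bounded for the minimizer. Since $\int hV_{\bar z}\,d^2z=0$, the energy equals
\[
  E_\rho(\Sig)-t\re\int\mu h^2\,d^2z+t^2\int\bigl(2|V_{\bar z}|^2-4\re(\mu hV_z)+|\mu h|^2\bigr)\,d^2z+O(t^3),
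\]
uniformly for bounded $\|dV\|$. Write $W_\mu=W'+\ii W''$ with $W',W''$ real. The coefficient of $t^2$ is
\[
  2D(V,V)-4D(W',V)+D(W',W')+D(W'',W'')+\|\psi_\mu\|^2 .
\]
It is least for $V=W'$, where it equals $\|\psi_\mu\|^2-\re D(W_\mu,W_\mu)$.
\end{proof}

\begin{remark}
The sign of $\cL_\theta$ expresses the plurisubharmonicity of the energy; see \cite{Tol12}. At a critical point, $\sum_k\cD_{\omega_k}$ is essentially the second fundamental form of the period map \cite{CPT01}. Its behavior under cyclic groups was used for a different purpose in \cite{CFG15}.
\end{remark}

\subsection{Area and energy}
Minimizing the energy over conformal structures goes back to \cite{SY79,SU82}. The next lemma is a simple case of the comparison in \cite{EM08}; see also \cite{Eji02}.

\begin{lemma}\label{lem:EM}
Let $\rho\in\Lambda^{2g}$, and let $\Sig$ be a local minimum of $E_\rho$ at which $\omega$ has no zeros. Then $X=\re\int\omega$ is a stable minimal immersion of area $E_\rho(\Sig)$. If the Hessian of $E_\rho$ at $\Sig$ is positive definite, then $\ker S$ consists of the normal parts of the constant vectors, and the nullity is $n$.
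\end{lemma}

\begin{proof}
By Lemma~\ref{lem:second}, $X$ is a conformal minimal immersion. Let $X_t$ be a smooth variation of $X$. Let $\Sig_t$ be the conformal structure induced by $X_t$, and put $\alpha_t=\re\omega_{\rho,\Sig_t}$. The area of $X_t$ is its energy on $\Sig_t$, and $dX_t-\alpha_t$ is exact. Therefore,
\begin{equation}\label{eq:area}
  \Area(X_t)=E_\rho(\Sig_t)+\frac12\int_{\Sig_t}|dX_t-\alpha_t|^2\,dA .
\end{equation}
Both terms have a local minimum at $t=0$, so $X$ is stable.

Suppose that the Hessian is positive definite, and let $X_t=X+tf$ with $f\in\ker S$. Both terms in \eqref{eq:area} then have vanishing second derivative. So $\Sig_t$ has zero velocity in $\cT_g$, which means that its first variation is a Lie derivative. After composing $X_t$ with a flow on $\Sig$, the induced conformal structure is constant up to $O(t^2)$, and thus $\alpha_t=dX+O(t^2)$. The new variation field $V$ has normal part $f$, and the last term of \eqref{eq:area} gives $dV=0$.

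Conversely, translations preserve area. A non-zero constant vector is not everywhere tangent to $\Sig$, because $g\ge2$. Hence, the nullity is $n$.
\end{proof}

We need local minima which survive a change of the periods.

\begin{definition}
A compact set $K\subset\cT_g$, $K\neq\emptyset$, \emph{traps} a period vector $\rho$ if, for every minimum point $\Sig$ of $E_\rho|_K$, the point $\Sig$ is interior to $K$, and $\omega_{\rho,\Sig}$ has no zeros and is not isotropic.
\end{definition}

\begin{lemma}\label{lem:trap}
The period vectors trapped by $K$ form an open cone in $(\R^n)^{2g}$. If $K$ traps $\rho\in\Lambda^{2g}$, then each minimum point of $E_\rho|_K$ gives a non-holomorphic stable minimal immersion into $\R^n/\Lambda$.
\end{lemma}

\begin{proof}
If $\rho_i\to\rho$, then minimum points of $E_{\rho_i}|_K$ accumulate only at minimum points of $E_\rho|_K$. The three conditions in the definition are open in $(\rho,\Sig)$, so the set is open. It is a cone since $E_{r\rho}=r^2E_\rho$. The last assertion follows from Lemmas~\ref{lem:holo} and~\ref{lem:EM}.
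\end{proof}

\subsection{Period matrices}
Let $\Omega$ be a symmetric $g\times g$ matrix with $Y=\im\Omega>0$. For $\rho=(a,b)$, let $c=c(\Omega)\in(\C^n)^g$ be the unique solution of $\re c=a$, $\re(\Omega c)=b$. We put $\cE(\Omega)=\frac12\langle Yc,\bar c\rangle$, where the inner product is summed over the $g$ entries.

Let $\vartheta_1,\dots,\vartheta_g$ be the holomorphic one-forms on $\Sig\in\cT_g$ dual to $A_1,\dots,A_g$, and let $\Omega$ be the matrix of their $B$-periods. Then $\omega_{\rho,\Sig}=\sum_lc_l\vartheta_l$, and $E_\rho(\Sig)=\cE(\Omega)$ by Riemann's bilinear relations.

\begin{lemma}\label{lem:period}
Let $\Omega'=\Omega+\Delta$ be a second such matrix, $Y'=\im\Omega'$, and $R=\re(\Delta c)$. Then
\[
  c(\Omega')=c+\ii Y'^{-1}R,\qquad 2\cE(\Omega')=2\cE(\Omega)+\im\langle\Delta c,c\rangle+\langle Y'^{-1}R,R\rangle .
\]
\end{lemma}

\begin{proof}
The vector $c+\ii Y'^{-1}R$ satisfies the equations defining $c(\Omega')$. Substituting it gives
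\[
  2\cE(\Omega')=2\cE(\Omega)+\langle(\im\Delta)c,\bar c\rangle+2\langle R,\im c\rangle+\langle Y'^{-1}R,R\rangle .
\]
Separating $c$ and $\Delta$ into real and imaginary parts shows that the two middle terms add up to $\im\langle\Delta c,c\rangle$.
\end{proof}

\section{Symmetry types and surfaces of genus four}\label{sec:types}

Here we find non-degenerate local minima of the energy for $n=5$ and $g=4$, and we deduce Theorem~\ref{thm:iwp}.

\subsection{A criterion by symmetry type}
Let $\gamma$ be a holomorphic automorphism of $\Sig\in\cT_g$. A function or tensor has \emph{type} $\chi\in\C$ if $\gamma^*$ multiplies it by $\chi$. Since $\gamma$ has finite order, every invariant subspace of $\cB$ or $\cQ$ is the direct sum of its parts of each type.

\begin{proposition}\label{prop:criterion}
Let $\omega^0$ be a $\C^3$-valued holomorphic one-form of type $\chi_0$ with $\langle\omega^0,\omega^0\rangle=0$, and let $s$ be a scalar holomorphic one-form of some type. Put
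\[
  \cN=\{\mu\in\cB:(\mu,s\theta)=0\text{ for all holomorphic one-forms }\theta\}.
\]
Suppose that
\begin{enumerate}[label=\textup{(\roman*)},itemsep=2pt]
\item the products of $s,\omega^0_1,\omega^0_2,\omega^0_3$ with holomorphic one-forms span $\cQ$;
\item $\chi\chi'\chi_0^2\ne1$ for all types $\chi,\chi'$, equal or not, which occur in $\cN$.
\end{enumerate}
Let $\rho$ be the period vector of the real part of $\omega=(\omega^0,\lambda s,-\ii\lambda s)$. Then, for all large $\lambda$, the surface $\Sig$ is a critical point of $E_\rho$ with positive definite Hessian.
\end{proposition}

\begin{proof}
We have $\langle\omega,\omega\rangle=0$, so $\Sig$ is critical. By Lemma~\ref{lem:second} and \eqref{eq:pair}, half of the Hessian is
\[
  \cH^0+2\lambda^2\cL_s,\qquad\text{where }\ \cH^0=\sum_{k=1}^3\cH_{\omega^0_k}.
\]
The form $\cL_s$ is non-negative, and its zero set is $\cN$ by \eqref{eq:kerL}.

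We claim that $\cH^0$ is positive definite on $\cN$. Let $\theta$ be a component of $\omega^0$, and let $\mu,\mu'\in\cN$ have types $\chi,\chi'$. The decomposition of $\mu\theta$ commutes with $\gamma^*$. So, up to additive constants, $W_\mu$ and $W_{\mu'}$ have types $\chi\chi_0$ and $\chi'\chi_0$. As $D$ is invariant under $\gamma$,
\[
  \cD_\theta(\mu,\mu')=\chi\chi'\chi_0^2\,\cD_\theta(\mu,\mu').
\]
By (ii), $\cD_\theta$ vanishes on $\cN$, and hence $\cH^0=\sum_k\cL_{\omega^0_k}$ there. If this sum vanishes at $\mu\in\cN$, then $\mu$ annihilates $\cQ$ by \eqref{eq:kerL} and (i), so $\mu=0$. The claim follows.

Consequently, the compact subset of the unit sphere of $\cB$ on which $\cH^0\le0$ is disjoint from $\cN$. On this subset, $\cL_s$ has a positive lower bound. Thus, $\cH^0+2\lambda^2\cL_s$ is positive on the whole unit sphere when $\lambda$ is large.
\end{proof}

\subsection{Cyclic triple covers}\label{ssec:triple}
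Let $P$ be a polynomial of degree five with simple roots, and let $\Sig$ be the compact Riemann surface of
\[
  y^3=P(x).
\]
Minimal surfaces with such conformal structures are studied in \cite{Sho07}. The function $x$ is totally ramified over the roots of $P$ and over $\infty$, so $\Sig$ has genus four. At the point $\infty$, the functions $x$ and $y$ have poles of orders three and five. The form $\theta=dx/y^2$ has a zero of order six there and no other zeros or poles. Hence,
\[
  \theta,\quad x\theta,\quad x^2\theta,\quad s=y\theta
\]
is a basis of the holomorphic one-forms. For $\kappa\in\C\setminus\{0\}$ and $\lambda>0$, let
\begin{equation}\label{eq:data}
  \omega^0=\kappa\bigl(1-x^2,\ \ii(1+x^2),\ 2x\bigr)\theta,\qquad \omega=(\omega^0,\ \lambda s,\ -\ii\lambda s).
\end{equation}
We fix a symplectic homology basis and denote the period vector of $\re\omega$ by $\rho^0$.

\begin{proposition}\label{prop:four}
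The form $\omega^0$ has no zeros, and $\omega$ is not isotropic. For all large $\lambda$, the surface $\Sig$ is a critical point of $E_{\rho^0}$ with positive definite Hessian. In particular, a small closed ball about $\Sig$ in $\cT_4$ traps $\rho^0$.
\end{proposition}

\begin{proof}
The forms $\theta$ and $x^2\theta$ have no common zero, so $\omega^0$ has none. Moreover,
\[
  \langle\omega(p),\omega(q)\rangle=\langle\omega^0(p),\omega^0(q)\rangle=-2\kappa^2\bigl(x(p)-x(q)\bigr)^2\theta(p)\theta(q).
\]
This vanishes for $p=q$, but not identically.

Let $\varpi=e^{2\pi\ii/3}$ and $\gamma(x,y)=(x,\varpi y)$. Then $\theta$ and $\omega^0$ have type $\varpi$, and $s$ has type $\varpi^2$. The nine products of holomorphic one-forms in Table~\ref{tab:types} are linearly independent, so they form a basis of $\cQ$. This gives condition (i) of Proposition~\ref{prop:criterion}.

\begin{table}[ht]
\centering
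\begin{tabular}{lccc}
\hline
quadratic differentials & dimension & type & dual type in $\cB$\\
\hline
$x^j\theta^2$, $0\le j\le4$ & $5$ & $\varpi^2$ & $\varpi$\\
$x^j\theta s$, $0\le j\le2$ & $3$ & $1$ & $1$\\
$s^2$ & $1$ & $\varpi$ & $\varpi^2$\\
\hline
\end{tabular}
\medskip
\caption{The Teichm\"uller directions of $y^3=P(x)$ by type.}
\label{tab:types}
\end{table}

The pairing of $\cB$ and $\cQ$ is invariant, so a type pairs only with its inverse. The products of $s$ with holomorphic one-forms span the last two rows of the table. Therefore, $\cN$ is the part of $\cB$ of type $\varpi$. Since $\varpi\cdot\varpi\cdot\varpi^2\ne1$, condition (ii) holds as well.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:iwp}]
Take $P=x^5-x$. Up to a rigid motion, the I-WP surface is parametrized by $X^0=\re\int\omega^0:\Sig\to\T^3$ for a suitable $\kappa$ \cite{LHN90}. The formulas
\[
  \xi=\frac{y^2}{x^2},\qquad \upsilon=x^2+\frac1{x^2}
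\]
define a holomorphic map $\phi$ from $\Sig$ onto the elliptic curve $\upsilon^2=\xi^3+4$, which is the hexagonal torus $C$. We compute
\[
  \phi^*\frac{d\xi}{\upsilon}=\phi^*\frac{2\,d\upsilon}{3\xi^2}=\frac{4(x^5-x)\,dx}{3y^4}=\frac43\,s .
\]
Normalize the metric of $C$ to be $|\frac34d\xi/\upsilon|^2$. Then $X=(X^0,\phi):\Sig\to\T^3\times C_\lambda$ satisfies $dX=\re\omega$. It is an embedding because $X^0$ is one. It is full because the five components of $\omega$ are linearly independent over $\R$. For large $\lambda$, Proposition~\ref{prop:four} and Lemmas~\ref{lem:holo} and~\ref{lem:EM} show that $X$ is non-holomorphic and stable, with nullity five.

A nearby torus is the image of $\T^3\times C_\lambda$ under a linear map $L$ close to the identity. By Lemma~\ref{lem:trap}, $L\rho^0$ is trapped by the same ball as $\rho^0$, and its minimum points tend to $\Sig$ as $L$ tends to the identity. The resulting immersions are $C^1$-close to $L\circ X$, so they are embeddings.
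\end{proof}

\section{Surfaces of higher genus}\label{sec:genus}

We now prove Theorem~\ref{thm:main}. Fix $\Sig$, $\omega$, and $\rho^0$ as in \S\ref{ssec:triple}, with $\lambda$ so large that Proposition~\ref{prop:four} applies. Until \S\ref{ssec:lattice}, we take $n=5$ and $g=4+k$ with $k\ge1$.

\subsection{Attaching handles}
We attach tori to $\Sig$ by opening nodes, a technique familiar in minimal surface theory from the work of Traizet \cite{Trz02}.

Let $\Sig^\sigma$ be the universal holomorphic family over a neighborhood of $\Sig=\Sig^0$ in $\cT_4$, with $\sigma\in\C^9$. We restrict $\sigma$ to a small closed ball $K_0$ on which $E_{\rho^0}$ has its only minimum at $0$. Choose $k$ disjoint coordinate discs $\{|z_j|<3\}$ in $\Sig^\sigma$, depending holomorphically on $\sigma$, such that $x$ is injective on each of them when $\sigma=0$. On the $j$th disc, write
\[
  \omega_{\rho^0,\Sig^\sigma}=G_j(\sigma,z_j)\,dz_j .
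\]

For $|p_j|<2$ and $\im\tau_j>0$, let $\zeta_j=z_j-p_j$, and let $T_j=\C/(\Z+\tau_j\Z)$, with coordinate $w_j$. We let $(\sigma,p,\tau)$ range over a compact set and fix a small $r>0$. For small $t_j\ne0$, remove the discs $|\zeta_j|\le|t_j|/r$ from $\Sig^\sigma$ and $|w_j|\le|t_j|/r$ from $T_j$. Then identify the remaining parts of the discs of radius $r$ by
\[
  \zeta_jw_j=t_j .
\]
The result has genus $g$. We mark it by the homology basis of $\Sig^\sigma$ and by the cycles $A_{4+j}$, $B_{4+j}$ of $T_j$ corresponding to $1$, $\tau_j$. At $t=0$, the family is a Kuranishi family of a stable curve all of whose nodes separate. We use two standard facts, valid for small $|t|$; see \cite[Ch.~XI]{ACG11} and \cite[Ch.~III]{Fay73}.
\begin{enumerate}[label=(\alph*),itemsep=2pt]
\item Where all $t_j\ne0$, the map from the parameters $(\sigma,p,\tau,t)$ to $\cT_g$ is a local biholomorphism.
\item Away from the necks, the normalized forms $\vartheta^t_1,\dots,\vartheta^t_g$ depend holomorphically on all parameters, including at $t_j=0$. At $t=0$, they are the normalized forms $\vartheta_1,\dots,\vartheta_4$ of $\Sig^\sigma$ and the forms $dw_j$, each extended by zero to the other components.
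\end{enumerate}

Let $\Omega$ be the block diagonal period matrix at $t=0$, and let $\Omega+\Delta$ be the period matrix at $t$. We write $\vartheta_l(p_j)$ for the value of $\vartheta_l/dz_j$ at $z_j=p_j$. On $T_j$, let $\eta_j=(\wp(w_j)+e_j)\,dw_j$, where the constant $e_j=e(\tau_j)$ makes the $A$-period zero. The following expansions are of the kind obtained in \cite{Fay73,Yam80}.

\begin{lemma}\label{lem:plumb}
For $l\le4$, we have $\vartheta^t_l=-t_j\vartheta_l(p_j)\eta_j+O(|t|^2)$ on compact subsets of $T_j\setminus\{0\}$. Moreover, $\Delta=O(|t|)$ and, for $l,l'\le4$,
\[
  \Delta_{l,4+j}=-2\pi\ii\,t_j\vartheta_l(p_j)+O(|t|^2),\qquad
  \Delta_{ll'}=2\pi\ii\sum_jt_j^2e_j\vartheta_l(p_j)\vartheta_{l'}(p_j)+O(|t|^3).
\]
\end{lemma}

\begin{proof}
The bound $\Delta=O(|t|)$ follows from (b). The core of the $j$th neck bounds, so the Laurent series of $\vartheta^t_l$ there has no residue term. It can thus be written as
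\[
  \vartheta^t_l=\sum_{\ell\ge0}\bigl(h_\ell\,\zeta_j^\ell\,d\zeta_j+h'_\ell\,w_j^\ell\,dw_j\bigr).
\]
By (b) and Cauchy's formula, $h_\ell$ and $h'_\ell$ are holomorphic in $t$. At $t=0$, we have $h_0=\vartheta_l(p_j)$ and $h'_\ell=0$ for all $\ell$. Since $\zeta_jw_j=t_j$, the principal parts seen from $T_j$ and from $\Sig^\sigma$ are, respectively,
\begin{equation}\label{eq:principal}
  -\sum_{\ell\ge0}t_j^{\ell+1}h_\ell\,\frac{dw_j}{w_j^{\ell+2}}\qquad\text{and}\qquad
  -\sum_{\ell\ge0}t_j^{\ell+1}h'_\ell\,\frac{d\zeta_j}{\zeta_j^{\ell+2}} .
\end{equation}

Expand $\vartheta^t_l$ in powers of $t$ on one component. Each term of positive order is a meromorphic form with zero $A$-periods. It is therefore determined by its principal parts, which can be read off from \eqref{eq:principal}. On $T_j$, the linear term is $-t_j\vartheta_l(p_j)\eta_j$. As $\wp$ has no constant term, it follows that $h'_0=-t_je_j\vartheta_l(p_j)+O(|t|^2)$. On $\Sig^\sigma$, the linear term then vanishes, and the quadratic term has principal parts $t_j^2e_j\vartheta_l(p_j)\,d\zeta_j/\zeta_j^2$.

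By the bilinear relations, a form on $\Sig^\sigma$ with zero $A$-periods and the single principal part $d\zeta_j/\zeta_j^2$ has period $2\pi\ii\,\vartheta_{l'}(p_j)$ on $B_{l'}$. In the same way, $\eta_j$ has $B$-period $2\pi\ii$. This gives the formulas for $\Delta$.
\end{proof}

\subsection{The reduced energy}
Let $v^*_1,\dots,v^*_k\in\C^5$ be unit null vectors, to be chosen below. For $\eps>0$, extend $\rho^0$ to a period vector $\rho^\eps$ of genus $g$ by
\[
  a_{4+j}=\eps\re v_j^*,\qquad b_{4+j}=\eps\re(\ii v_j^*).
\]
For the block diagonal matrix $\Omega$, one checks that $c_{4+j}=\eps v_j$, where
\begin{equation}\label{eq:v}
  v_j=\frac{\ii(\bar\tau_j-\ii)}{2\im\tau_j}\bigl(v_j^*+m_j\overline{v_j^*}\bigr),\qquad m_j=\frac{\bar\tau_j+\ii}{\bar\tau_j-\ii}.
\end{equation}
The map $\tau_j\mapsto m_j$ is a diffeomorphism from the upper half plane onto the unit disc. We scale the neck parameters by
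\[
  t_j=\frac{\eps u_j}{2\pi},\qquad u_j\in\C\setminus\{0\},
\]
and denote by $\omega^\eps$ the form associated with $\rho^\eps$ on the resulting surface.

\begin{lemma}\label{lem:expand}
Write $G_j=G_j(\sigma,p_j)$. Uniformly for $(\sigma,p,\tau,u)$ in compact sets,
\begin{equation}\label{eq:expand}
  2E_{\rho^\eps}=2E_{\rho^0}(\Sig^\sigma)+\eps^2\sum_jF_j(\sigma;p_j,\tau_j,u_j)+O(\eps^3),
\end{equation}
where
\[
  F_j=\im\tau_j\,|v_j|^2-2\re\bigl(u_j\langle G_j,v_j\rangle\bigr)+\frac{|\im(u_jG_j)|^2}{\im\tau_j}
      +\frac1{2\pi}\re\bigl(u_j^2e_j\langle G_j,G_j\rangle\bigr).
\]
Away from the nodes, $\omega^\eps=\omega_{\rho^0,\Sig^\sigma}+O(\eps)$ on $\Sig^\sigma$ and $\eps^{-1}\omega^\eps=\hat\omega_j+O(\eps)$ on $T_j$, where
\begin{equation}\label{eq:hat}
  \hat\omega_j=\Bigl(v_j+\ii\,\frac{\im(u_jG_j)}{\im\tau_j}\Bigr)dw_j-\frac{u_j}{2\pi}\,G_j\eta_j .
\end{equation}
\end{lemma}

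\begin{proof}
We apply Lemma~\ref{lem:period}. First, $2\cE(\Omega)=2E_{\rho^0}(\Sig^\sigma)+\eps^2\sum_j\im\tau_j|v_j|^2$. Since $\sum_{l\le4}c_l\vartheta_l(p_j)=G_j$, Lemma~\ref{lem:plumb} gives
\[
  \langle\Delta c,c\rangle=\eps^2\sum_j\Bigl(\frac{\ii}{2\pi}u_j^2e_j\langle G_j,G_j\rangle-2\ii\,u_j\langle G_j,v_j\rangle\Bigr)+O(\eps^3).
\]
It also gives $R_l=O(\eps^2)$ for $l\le4$ and $R_{4+j}=\eps\im(u_jG_j)+O(\eps^2)$. As $Y'=Y+O(\eps)$, we obtain \eqref{eq:expand}. The remaining assertions follow from $\omega^\eps=\sum_l(c+\ii Y'^{-1}R)_l\,\vartheta_l^t$, together with (b) and the first statement of Lemma~\ref{lem:plumb}.
\end{proof}

The handles decouple in \eqref{eq:expand}, so they can be placed one at a time. We take each of them almost parallel to the plane of the last two coordinates. A small tilt then selects its position.

\begin{lemma}\label{lem:reduced}
For each $j$, there are a unit null vector $v_j^*$ and a compact set $K_j$ of parameters $(p_j,\tau_j,u_j)$ with $u_j\ne0$ such that every minimum point of $F_j(0;\cdot)$ on $K_j$ is an interior point and satisfies $v_j\notin\Span_\C\{G_j,\bar G_j\}$.
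\end{lemma}

\begin{proof}
We put $\sigma=0$ and drop the index $j$.

\emph{Step 1: the neck parameter.} Since $G$ is null, $|\im(uG)|^2=\frac12|u|^2|G|^2$, and
\[
  F=\im\tau\,|v|^2-2\re\bigl(u\langle G,v\rangle\bigr)+\frac{|u|^2|G|^2}{2\im\tau}.
\]
As a function of $u\in\C$, this has its only minimum at
\begin{equation}\label{eq:u}
  u=2\im\tau\;\overline{\langle G,v\rangle}\big/|G|^2 .
\end{equation}
The minimum value is $\hat F=\im\tau\,(|v|^2-2|\langle G,v\rangle|^2/|G|^2)$. Using \eqref{eq:v} and $1-|m|^2=4\im\tau/|\bar\tau-\ii|^2$, we find
\begin{equation}\label{eq:Fhat}
  \hat F=1+2\,\frac{|m|^2-|\alpha+m\beta|^2}{1-|m|^2},\qquad
  \alpha=\frac{\langle G,v^*\rangle}{|G|},\quad \beta=\frac{\langle G,\overline{v^*}\rangle}{|G|}.
\end{equation}

\emph{Step 2: the tilt.} Let $\mathbf n=(0,0,0,1,-\ii)/\sqrt2$. By \eqref{eq:data} and Proposition~\ref{prop:four}, $G(p)$ is the sum of a non-zero null vector $G^0(p)\in\C^3\times\{0\}$ and a multiple of $\mathbf n$. For small $\delta>0$, we take the unit null vector
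\[
  v^*=\sqrt{1-\delta^2}\;\mathbf n+\delta\,\frac{\overline{G^0(0)}}{|G^0(0)|}.
\]
Then $\alpha=\delta\alpha_0$ and $\beta=\beta_0+O(\delta)$, where $\beta_0=\langle G,\bar{\mathbf n}\rangle/|G|$ and
\[
  \alpha_0=\frac{\langle G^0(p),\overline{G^0(0)}\rangle}{|G(p)|\,|G^0(0)|},\qquad
  1-|\beta_0|^2=\frac{|G^0(p)|^2}{|G(p)|^2}>0 .
\]
Write $m=\delta\nu$. Uniformly for $(p,\nu)$ in compact sets, \eqref{eq:Fhat} becomes
\[
  \hat F=1+2\delta^2\bigl(\Psi(p,\nu)+O(\delta)\bigr),\qquad \Psi=|\nu|^2-|\alpha_0+\nu\beta_0|^2 .
\]
Since $|\beta_0|<1$, the function $\Psi(p,\cdot)$ has a unique minimum point, and
\[
  \min_\nu\Psi=-\frac{|\alpha_0|^2}{1-|\beta_0|^2}
  =-\frac{|\langle G^0(p),\overline{G^0(0)}\rangle|^2}{|G^0(p)|^2\,|G^0(0)|^2}\ \ge\ -1 .
\]
Equality holds exactly when $G^0(p)$ is parallel to $G^0(0)$. By \eqref{eq:data}, this means that $x$ takes the same value at the two points, that is, $p=0$. So $\Psi$ has a unique minimum point $(0,\nu_0)$, with value $-1$.

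\emph{Step 3: the compact set.} Let $K'=\{|p|\le1,\ |\nu-\nu_0|\le1\}$. For small $\delta$, all minimum points of $\hat F$ on $K'$ are interior, and $\hat F<1$ at them. By \eqref{eq:Fhat}, $\alpha+m\beta\ne0$ there. Hence, $\langle G,v\rangle\ne0$, and the number \eqref{eq:u} is not zero.

Next, $\mathbf n\notin\Span_\C\{G,\bar G\}$ for every $p$, because $G^0$ and $\overline{G^0}$ are linearly independent. As $v\to\mathbf n$ uniformly on $K'$ when $\delta\to0$, the same is true of $v$ for small $\delta$.

Fix such a $\delta$. The minimum points of $F$ on $K'\times\C$ form a compact set on which $u\ne0$. We let $K_j$ be the product of $K'$ with a closed annulus in $\C\setminus\{0\}$ whose interior contains these values of $u$.
\end{proof}

\begin{proposition}\label{prop:handles}
For every $g\ge4$, some period vector in $(\R^5)^{2g}$ is trapped by a compact subset of $\cT_g$.
\end{proposition}

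\begin{proof}
For $g=4$, this is Proposition~\ref{prop:four}. For $g>4$, let $K^\eps\subset\cT_g$ be the image of $\hat K=K_0\times K_1\times\dots\times K_k$, where $t=\eps u/2\pi$. We show that $K^\eps$ traps $\rho^\eps$ for small $\eps$. By compactness, it suffices to consider a convergent sequence of minimum points of $E_{\rho^\eps}$ on $\hat K$, with $\eps\to0$, and to verify the three conditions far along this sequence.

\emph{Step 1: the minimum is interior.} Denote the minimum points by $(\sigma_\eps,q_\eps)$, where $q=(p,\tau,u)$. Let $F=\sum_jF_j$, and let $q_*$ minimize $F(0;\cdot)$ on $K_1\times\dots\times K_k$. Comparing with $(0,q_*)$ in \eqref{eq:expand}, we get
\[
  2\bigl(E_{\rho^0}(\Sig^{\sigma_\eps})-E_{\rho^0}(\Sig)\bigr)+\eps^2F(\sigma_\eps;q_\eps)\le\eps^2F(0;q_*)+O(\eps^3).
\]
The first term is non-negative and tends to zero, so $\sigma_\eps\to0$. Dropping it and dividing by $\eps^2$, we see that the limit of $q_\eps$ minimizes $F(0;\cdot)$, and hence each $F_j(0;\cdot)$. By Lemma~\ref{lem:reduced}, $(\sigma_\eps,q_\eps)$ is eventually interior to $\hat K$. By (a), its image is interior to $K^\eps$.

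\emph{Step 2: the form is not isotropic.} By Lemma~\ref{lem:expand}, $\omega^\eps$ converges to $\omega$ on $\Sig$ away from the nodes. Since $\omega$ is not isotropic, neither is $\omega^\eps$ for small $\eps$.

\emph{Step 3: the form has no zeros.} Consider the forms $\hat\omega_j$ for the limiting parameters. By \eqref{eq:hat}, $\hat\omega_j$ equals $v_j\,dw_j$ modulo $\Span_\C\{G_j,\bar G_j\}$. So it has no zeros, by Lemma~\ref{lem:reduced}. The form $\omega$ has no zeros either. It remains to exclude zeros of $\omega^\eps$ which run into the nodes, and we do this by counting.

Choose $\xi\in\C^5$ with $\langle\xi,G_j\rangle\ne0$ for all $j$. The scalar form $\langle\xi,\omega\rangle$ has six zeros on $\Sig$, counted with multiplicity, and none is at a node. Since $u_j\ne0$, the form $\langle\xi,\hat\omega_j\rangle$ has a double pole at $0$, and hence two zeros on $T_j\setminus\{0\}$. By Hurwitz's theorem, $\langle\xi,\omega^\eps\rangle$ has $6+2k$ zeros converging to these points. As $6+2k=2g-2$, it has no other zeros. Near these points, $\omega^\eps$ or $\eps^{-1}\omega^\eps$ converges uniformly to a form without zeros. Thus, $\omega^\eps$ vanishes nowhere for small $\eps$.
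\end{proof}

\subsection{The lattice}\label{ssec:lattice}
It remains to fit the periods into a given torus.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\T=\R^n/\Lambda$, and regard $\R^5$ as a subspace of $\R^n$. By Proposition~\ref{prop:handles} and Lemma~\ref{lem:trap}, some compact set $K\subset\cT_g$ traps a non-empty open cone $U\subset(\R^n)^{2g}$. We may assume that all elements of $U$ have the maximal rank $\min\{n,2g\}$.

\emph{Step 1: excluding coverings.} Suppose that a conformal immersion of some $\Sig\in K$ with period vector $\rho$ factors through a covering $\varphi:\Sig\to\Sig'$ of degree $d\ge2$. Comparing Euler characteristics gives $d\le2g-2$ and $b_1(\Sig')<2g$. The components of $\rho$ lie in the proper subspace $\varphi^*H^1(\Sig';\R)$ of $H^1(\Sig;\R)=\R^{2g}$.

Let $\varphi_*$ be the transfer map. Then $\varphi^*\varphi_*$ is an integer matrix, equal to $d$ times the projection onto this subspace which is orthogonal for the $L^2$ norm of harmonic forms. These norms are uniformly equivalent over $K$. So only finitely many such matrices, and thus finitely many such subspaces, can occur. After removing finitely many proper subspaces from $U$, no such factorization is possible.

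\emph{Step 2: choosing the periods.} The open cone $U$ contains a rational multiple of a point of $\Lambda^{2g}$, and hence a point $\rho\in\Lambda^{2g}$. For any fixed $\rho'\in\Lambda^{2g}$, the vectors $\rho_N=N\rho+\rho'$ lie in $U$ for all large integers $N$. By Lemma~\ref{lem:trap}, they give non-holomorphic stable minimal immersions of genus $g$ into $\T$. Their areas are $N^2\min_KE_{\rho+\rho'/N}$, which tend to infinity. If $n\le2g$, then the periods span $\R^n$, so the immersions are full.

\emph{Step 3: the fundamental group.} Let $n<2g$, and view $\rho$ as a homomorphism $\Z^{2g}\to\Lambda$. By the Smith normal form, there are bases in which its $n\times2g$ matrix is diagonal. In these bases, let $\rho'$ have the entry $1$ in the positions $(i,i+1)$, $1\le i\le n$, and $0$ elsewhere. The columns $2,\dots,n+1$ of $\rho_N$ then form a triangular matrix of determinant one. Therefore, $\rho_N$ maps onto $\Lambda=\pi_1(\T)$.
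\end{proof}

\begin{thebibliography}{AMP02}

\bibitem[ACG11]{ACG11} E.~Arbarello, M.~Cornalba, and P.~Griffiths, \emph{Geometry of algebraic curves, Volume II}, Springer, 2011.

\bibitem[AM00]{AM00} C.~Arezzo and M.~Micallef, \emph{Minimal surfaces in flat tori}, Geom. Funct. Anal. \textbf{10} (2000), 679--701.

\bibitem[AMP02]{AMP02} C.~Arezzo, M.~Micallef, and G.~P.~Pirola, \emph{Stable minimal surfaces of finite total curvature}, Comm. Anal. Geom. \textbf{10} (2002), 11--22.

\bibitem[CKM25]{CKM25} D.~R.~Cheng, S.~Karigiannis, and J.~Madnick, \emph{Holomorphicity of parabolic stable minimal surfaces of high codimension}, arXiv:2509.22155.

\bibitem[CFG15]{CFG15} E.~Colombo, P.~Frediani, and A.~Ghigi, \emph{On totally geodesic submanifolds in the Jacobian locus}, Internat. J. Math. \textbf{26} (2015).

\bibitem[CPT01]{CPT01} E.~Colombo, G.~P.~Pirola, and A.~Tortora, \emph{Hodge--Gaussian maps}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. \textbf{30} (2001), 125--146.

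\bibitem[Eji02]{Eji02} N.~Ejiri, \emph{A differential-geometric Schottky problem, and minimal surfaces in tori}, Contemp. Math. \textbf{308} (2002), 101--144.

\bibitem[EM08]{EM08} N.~Ejiri and M.~Micallef, \emph{Comparison between second variation of area and second variation of energy of a minimal surface}, Adv. Calc. Var. \textbf{1} (2008), 223--239.

\bibitem[Fay73]{Fay73} J.~Fay, \emph{Theta functions on Riemann surfaces}, Lecture Notes in Math. 352, Springer, 1973.

\bibitem[FS23]{FS23} A.~Fraser and R.~Schoen, \emph{Stability and largeness properties of minimal surfaces in higher codimension}, arXiv:2303.07423.

\bibitem[IT92]{IT92} Y.~Imayoshi and M.~Taniguchi, \emph{An introduction to Teichm\"uller spaces}, Springer, 1992.

\bibitem[Kar89]{Kar89} H.~Karcher, \emph{The triply periodic minimal surfaces of Alan Schoen and their constant mean curvature companions}, Manuscripta Math. \textbf{64} (1989), 291--357.

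\bibitem[KS26]{KS26} M.~Karpukhin and M.~B.~Schulz, \emph{Index and nullity of minimal surfaces via representation theory}, arXiv:2610.03023.

\bibitem[LW26]{LW26} C.~Li and Y.~Wang, \emph{Holomorphicity and sharp systolic estimates for stable minimal surfaces}, arXiv:2611.41897.

\bibitem[LHN90]{LHN90} S.~Lidin, S.~T.~Hyde, and B.~W.~Ninham, \emph{Exact construction of periodic minimal surfaces: the I-WP surface and its isometries}, J. Phys. France \textbf{51} (1990), 801--813.

\bibitem[Mee90]{Mee90} W.~H.~Meeks III, \emph{The theory of triply periodic minimal surfaces}, Indiana Univ. Math. J. \textbf{39} (1990), 877--936.

\bibitem[Mic84]{Mic84} M.~Micallef, \emph{Stable minimal surfaces in Euclidean space}, J. Differential Geom. \textbf{19} (1984), 57--84.

\bibitem[Mic86]{Mic86} M.~Micallef, \emph{Stable minimal surfaces in flat tori}, Contemp. Math. \textbf{49} (1986), 73--78.

\bibitem[SU82]{SU82} J.~Sacks and K.~Uhlenbeck, \emph{Minimal immersions of closed Riemann surfaces}, Trans. Amer. Math. Soc. \textbf{271} (1982), 639--652.

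\bibitem[ST26]{ST26} N.~Sagman and T.-R.~Thalmaier, \emph{Holomorphicity of stable minimal surfaces of low genus}, arXiv:2605.04399.

\bibitem[Sch70]{Sch70} A.~H.~Schoen, \emph{Infinite periodic minimal surfaces without self-intersections}, NASA Technical Note D-5541, 1970.

\bibitem[SY79]{SY79} R.~Schoen and S.-T.~Yau, \emph{Existence of incompressible minimal surfaces and the topology of three dimensional manifolds with non-negative scalar curvature}, Ann. of Math. \textbf{110} (1979), 127--142.

\bibitem[Sho07]{Sho07} T.~Shoda, \emph{Trigonal minimal surfaces in flat tori}, Pacific J. Math. \textbf{232} (2007), 401--422.

\bibitem[Tol12]{Tol12} D.~Toledo, \emph{Hermitian curvature and plurisubharmonicity of energy on Teichm\"uller space}, Geom. Funct. Anal. \textbf{22} (2012), 1015--1032.

\bibitem[Trz02]{Trz02} M.~Traizet, \emph{An embedded minimal surface with no symmetries}, J. Differential Geom. \textbf{60} (2002), 103--153.

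\bibitem[Tra26]{Tra26} H.~Tran, \emph{The Morse index of prismatic free boundary minimal surfaces in the unit ball}, arXiv:2610.02078.

\bibitem[Yam80]{Yam80} A.~Yamada, \emph{Precise variational formulas for abelian differentials}, Kodai Math. J. \textbf{3} (1980), 114--143.

\end{thebibliography}

\end{document}
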